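\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\bigskip}

\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\fa{{\mathfrak a}}\def\fc{{\mathfrak c}}\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}\def\fk{{\mathfrak k}}\def\fl{{\mathfrak l}}
\def\fn{{\mathfrak n}}\def\fp{{\mathfrak p}}\def\fr{{\mathfrak r}}
\def\fs{{\mathfrak s}}\def\fu{{\mathfrak u}}\def\fv{{\mathfrak v}}
\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cO{{\mathcal O}}
\def\eps{\varepsilon}\def\ph{\varphi}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

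\title{On the Tightness of Homogeneous Contact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a homogeneous contact manifold, i.e., a contact manifold on which a finite dimensional Lie group acts transitively by contactomorphisms. Neither $M$ nor the isotropy group is required to be compact, and there need not be an invariant contact form.

We prove that $M$ is tight. In fact, each compact subset of its universal cover embeds into the strictly pseudoconvex boundary of a compact K\"ahler manifold.
\end{abstract}

\section{Introduction}

Contact structures come in two kinds. Those which contain an {\em overtwisted disc} are governed by homotopy theory, as was shown by Y. Eliashberg in dimension three (\cite{El}) and by Borman, Eliashberg and Murphy in general (\cite{BEM}). The remaining ones are called {\em tight}. For closed manifolds, the main source of tightness is the existence of a symplectic filling (\cite{Ni, MNW, SSZ}).

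The study of {\em homogeneous} contact manifolds goes back to Boothby and Wang (\cite{BW}). Up to coverings, such a manifold is either a prequantization of a coadjoint orbit or the space of rays of a conical coadjoint orbit (\cite{Al}). If it is compact and has an invariant contact form, then it bounds a symplectic disc bundle and hence is tight. Much less is known in the non-compact case. Riemannian criteria for tightness in dimension three were given in \cite{EKM}, and E. Bellini proved that all left invariant contact structures on three dimensional Lie groups are tight (\cite{Be}).

To our knowledge, it has remained open whether a homogeneous contact manifold can be overtwisted. One difficulty is that the isotropy group is in general not compact, so that there is no invariant metric. Another is that the coadjoint orbit need not be closed, and its closure may be very singular. The rays of a nilpotent orbit of a real simple Lie group show both phenomena. We answer the question in all dimensions and for all groups.

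\bigskip\noindent
{\bf Main Theorem} {\em Let $M$ be a connected contact manifold of dimension at least three on which a Lie group acts transitively by contactomorphisms. Then each compact subset of the universal cover of $M$ has a neighborhood which is contactomorphic to an open subset of the strictly pseudoconvex boundary of a compact K\"ahler manifold. In particular, $M$ and all its coverings are tight.}

\bigskip
The hypothesis cannot be weakened to cohomogeneity one, as there are overtwisted contact structures on $S^3$ which are invariant under a $2$-torus (\cite{Le}). It is also essential that the group be finite dimensional, since the full contactomorphism group of a connected contact manifold is always transitive.

Two deep results enter the proof: the tightness of weakly fillable contact manifolds (\cite{SSZ}), and the description of adjoint orbits by Nahm's equations (\cite{Kr, Bi1, Kov}). We state them in section \ref{sec:prelim}, where we also introduce {\em algebraic cones}, whose links serve as our models.

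In section \ref{sec:reduction} we reduce the construction of these models to two types of orbits of semi-simple groups. The method is a contact version of the induction procedure of Mackey and Kirillov, in the symplectic form of \cite{KKS}. Section \ref{sec:orbits} treats these two types by means of the K\"ahler structures on real orbits which are due to Vergne and Brylinski in the nilpotent case (\cite{Ve, Br}) and to Biquard in general (\cite{Bi2}). In section \ref{sec:filling} we embed compact subsets of links into closed fillable contact manifolds, from which the Main Theorem follows.

\section{Preliminaries} \label{sec:prelim}

\subsection{Fillings and homogeneous contact manifolds}

A {\em weak filling} of a closed contact manifold $(N, \xi = \ker \alpha)$ is a compact symplectic manifold $(W, \Omega)$ with oriented boundary $N$ such that for all $t \geq 0$ the form $(\Omega + t\, d\alpha)|_\xi$ is symplectic and defines the same orientation as $d\alpha|_\xi$ (\cite{MNW}). A compact K\"ahler manifold with strictly pseudoconvex boundary is a weak filling, since both $\Omega$ and $d\alpha$ are positive $(1,1)$-forms on $\xi$.

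\begin{thm}[\cite{SSZ}] \label{thm:SSZ}
A closed contact manifold which has a weak filling is tight.
\end{thm}

We call an action of a Lie group $G$ on a contact manifold $M$ {\em admissible} if $G$ is connected and acts transitively by contactomorphisms with connected stabilizer $H$. The last condition means that $\pi_1(G) \to \pi_1(M)$ is onto. We allow $\dim M = 1$. The contact structure of $M = G/H$ is then cooriented. It is given by an element $0 \neq f \in \fg^*$ whose ray $\R_+ f$ is $H$-invariant, and the contact condition reads
\begin{equation} \label{eq:h}
\fh = \{ X \in \ker f \mid f([X, \ker f]) = 0 \}.
\end{equation}
A contact vector field which is everywhere tangent to the contact distribution vanishes. Hence, if $G$ acts effectively, then $\ker f$ contains no non-zero ideal.

If $\alpha$ is an invariant $1$-form, then we take $X \mapsto \alpha(X_M)$ as the moment map of $d\alpha$. This fixes our signs. The {\em orbit form} of a coadjoint orbit is the invariant symplectic form whose moment map is the inclusion. We shall also need the following fibration.

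\begin{thm}[\cite{Mo}] \label{thm:Mostow}
Let $G$ be a connected Lie group and $L \subset G$ a closed subgroup with finitely many components. Let $C \subset K$ be maximal compact subgroups of $L$ and $G$. Then there are a real $C$-module $V$ and a $K$-equivariant diffeomorphism $G/L \cong K \times_C V$ which takes $K/C$ to the zero section.
\end{thm}

\subsection{Algebraic cones}

We put $d^c u := -\frac12 du \circ J$, so that $dd^c = i \partial \bar\partial$. Let $\cL$ be an algebraic line bundle on a smooth connected quasi-projective variety $X$, and let $Y$ be the complement of the zero section in $\cL^{-1}$. We regard sections of $\cL^k$ as functions on $Y$ which are homogeneous of degree $k$. Recall that $\cL$ is ample iff $Y$ is quasi-affine.

\begin{df} \label{df:cone}
Let $\ph: Y \to \R$ be smooth. We call $(Y, \ph)$ an {\em algebraic cone} if
\begin{enumerate}
\item $\ph(cy) = \ph(y) + \log |c|^2$ for $c \in \C^*$, and $dd^c \ph$ is the pullback of a K\"ahler form on $X$,
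\item $\cL$ is ample,
\item for each $k$, every holomorphic section of $\cL^k$ is a locally uniform limit of regular sections.
\end{enumerate}
Its {\em link} is $N := \ph^{-1}(0)$ with the contact form $\alpha := d^c \ph|_N$. For a compact connected Lie group $K$, we speak of an {\em algebraic $K$-cone} if $K_\C$ acts algebraically on $Y$, commuting with $\C^*$, and $K$ preserves $\ph$.
\end{df}

Note that no growth condition is imposed on $\ph$.

\begin{df}
A cooriented contact manifold $M$ with a contact action of $K$ is called {\em $K$-algebraic} if each compact subset of $M$ has a $K$-invariant neighborhood with a $K$-equivariant, coorientation preserving, open contact embedding into the link of an algebraic $K$-cone.
\end{df}

This property is preserved by two constructions.

\begin{lem} \label{lem:product}
\begin{enumerate}
\item Let $(Y, \ph)$ be an algebraic $K$-cone with link $(N, \alpha)$, and let $W$ be a smooth connected affine $K_\C$-variety with a $K$-invariant strictly plurisubharmonic function $\psi$. Then $(W \times Y, \psi + \ph)$ is an algebraic $K$-cone with link $(W \times N, d^c \psi + \alpha)$.
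\item Let $M$ be $K$-algebraic with a $K$-invariant contact form $\alpha_M$, and let $(W, \Omega)$ be a symplectic $K$-module. Then $(W \times M, \alpha_M - \frac12 \Omega(w, dw))$ is $K$-algebraic.
\end{enumerate}
\end{lem}

\begin{proof}
The first two conditions of Definition~\ref{df:cone} are clear. The third holds because sums of products of holomorphic functions on $W$ and holomorphic sections on $X$ are dense, and regular functions are dense in the holomorphic functions on $W$. The link is identified with $W \times Y/\R_+$, and $d^c \ph$ is the pullback of $\alpha$ under $Y \to Y/\R_+ = N$. This shows the first part.

For the second, choose a $K$-invariant complex structure on $W$ compatible with $-\Omega$. Then $-\frac12 \Omega(w, dw) = d^c \psi$ for a positive definite Hermitian form $\psi$. If $j$ is an equivariant contact embedding of an open subset of $M$ into $N$, then $j^* \alpha = u \alpha_M$ for an invariant function $u > 0$. The embedding $(w, m) \mapsto (\sqrt{u(m)}\, w, j(m))$ pulls $d^c \psi + \alpha$ back to $u (d^c \psi + \alpha_M)$.
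\end{proof}

Let $E \to B$ be a fiber bundle whose fiber $M'$ carries a cooriented hyperplane field $\ker \alpha'$ preserved by the structure group. Let $\Ind(E)$ be the set of those rays in $T^*E$ whose restriction to the fiber is the ray of $\alpha'$, endowed with the tautological hyperplane field. Over a trivializing open set $B_0 \subset B$, it equals $(T^*B_0 \times M', \ker(\lambda_{can} + \alpha'))$. Thus, $\Ind(E)$ is a contact manifold iff $M'$ is one.

\begin{lem} \label{lem:induce}
Let $C \subset K$ be compact connected Lie groups and $V$ a real $C$-module. If $M'$ is $C$-algebraic and $E := K \times_C (V \times M') \to K \times_C V$, then $\Ind(E)$ is $K$-algebraic.
\end{lem}

\begin{proof}
A compact subset of $\Ind(E)$ involves only a compact subset of $M'$, and $\Ind$ is compatible with equivariant open contact embeddings. So we may assume that $M'$ is the link $(N', \alpha')$ of an algebraic $C$-cone $(Y', \ph')$. Then $\Ind(E) = Z/C$, where $Z \subset T^*K \times T^*V \times N'$ is the set of points at which $\tilde\alpha := \lambda_{can} + \alpha'$ vanishes on the $C$-orbit, and the contact structure is induced by $\tilde\alpha$.

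Using invariant inner products, identify $T^*K \times T^*V$ with $W := K_\C \times V_\C$ by
\[
(k, \eta, q, p) \longmapsto (k \exp(-i\eta), q - ip).
\]
Then $\psi := |\eta|^2 + |p|^2$ is strictly plurisubharmonic and $d^c \psi = \lambda_{can}$ (\cite{GS}). By Lemma~\ref{lem:product}, $\tilde Y := W \times Y'$ with $\tilde\ph := \psi + \ph'$ is an algebraic $(K \times C)$-cone whose link has the contact form $\tilde\alpha$. Let
\[
\pi: \tilde Y \longrightarrow Y := K_\C \times_{C_\C} (V_\C \times Y').
\]
As $Y'$ is an invariant open subset of an affine $(C_\C \times \C^*)$-variety, $Y$ is quasi-affine. The third condition of Definition~\ref{df:cone} passes from $\tilde Y$ to $Y$ by averaging over $C$.

On each $C_\C$-orbit, $\tilde\ph$ induces a function on the symmetric space $C \backslash C_\C$. Its three summands are convex along geodesics, being plurisubharmonic and $C$-invariant. The summand $|\eta|^2$ is strictly convex and grows quadratically, since it is a squared distance in $K_\C/K$. The other two are bounded below by a function of linear growth. So this function has a unique critical point, which is a non-degenerate minimum.

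Let $\tilde Z \subset \tilde Y$ be the set of these minima. It is the set of points at which $d^c \tilde\ph$ vanishes on the $C$-orbit, and $\tilde Z/C \to Y$ is a diffeomorphism. Define $\ph$ on $Y$ by $\ph \circ \pi = \tilde\ph$ on $\tilde Z$. As $\tilde\ph - \ph \circ \pi \geq 0$ vanishes on $\tilde Z$, we have $d^c \tilde\ph = \pi^* d^c \ph$ at the points of $\tilde Z$. Hence $dd^c \ph$ comes from the K\"ahler quotient of $\tilde Y/\C^*$ by $C$, and $(Y, \ph)$ is an algebraic $K$-cone with link $Z/C$.
\end{proof}

\subsection{Nahm's equations}

Let $U$ be a compact connected semi-simple Lie group with trivial center. Let $\tau \in \fu$, and let $\sigma_1, \sigma_2, \sigma_3 \in \fu$ commute with $\tau$ and satisfy $[\sigma_i, \sigma_j] = -\sigma_k$ for all cyclic permutations $(i,j,k)$ of $(1,2,3)$. We allow $\tau = 0$ and $\sigma_i = 0$. Nahm's equations
\[
\dot T_i + [T_0, T_i] = [T_j, T_k], \qquad T_0, \ldots, T_3: [0, \infty) \longrightarrow \fu,
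\]
have the solution
\[
m_0 := \left( 0,\ \tau + \frac{\sigma_1}{t+1},\ \frac{\sigma_2}{t+1},\ \frac{\sigma_3}{t+1} \right).
\]
Let $\cM$ be the space of solutions asymptotic to $m_0$, modulo gauge transformations which are trivial at $t = 0$, as constructed in \cite{Bi1}. The group $U$ acts on $\cM$ by gauge transformations which are trivial for large $t$.

The following theorem is due to Kronheimer for $\tau = 0$ (\cite{Kr}) and to Biquard in general (\cite{Bi1}). The first part was also obtained by Kovalev (\cite{Kov}). See \cite{Bi2} and \cite[section 2]{Bie} for further accounts.

\begin{thm} \label{thm:Nahm}
The $L^2$-metric makes $\cM$ a hyperk\"ahler manifold, with $U$-invariant complex structures $I_i$ and K\"ahler forms $\omega_i$. If $\fu \cong \fu^*$ by a suitable multiple $\langle\ ,\ \rangle$ of the Killing form, then $T_i(0)$ is the moment map of $\omega_i$. Moreover, the following hold.
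\begin{enumerate}
\item $\mu := (T_1 + iT_2)(0)$ is a diffeomorphism from $\cM$ onto the $U_\C$-orbit of $\tau + \sigma_1 + i\sigma_2$ which takes $\omega_1 + i\omega_2$ to the complex orbit form.
\item Let $P \subset U_\C$ be the parabolic subgroup for which the orbit form of $\Ad(U)\tau = U_\C/P$ is K\"ahler, and let $\fn$ be the nilradical of its Lie algebra. Let $\cO_1$ be the orbit of $e := \sigma_2 + i\sigma_3$ under the centralizer of $\tau$ in $U_\C$. Then there is a $U$-equivariant biholomorphism
\[
(\cM, I_1) \cong U_\C \times_P (\cO_1 + \fn)
\]
under which $m_0 = [1, e]$, and $\beta := (T_2 + iT_3)(0)$ becomes the map $[g, \xi] \mapsto \Ad(g) \xi$.
\end{enumerate}
\end{thm}

In the second part, the point of $U_\C/P$ assigned to a solution is the filtration of $\fu_\C$ by the exponential growth rates of the solutions of $\dot\xi + [T_0 - iT_1, \xi] = 0$.

\section{Semi-simple reductions} \label{sec:reduction}

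If $\fs$ is a real semi-simple Lie algebra, then we identify $\fs^*$ with $\fs$ by the multiple $\langle\ ,\ \rangle$ of the Killing form from Theorem~\ref{thm:Nahm}. We write $x = x_h + x_e + x_n$ for the Jordan decomposition of $x \in \fs$ into commuting hyperbolic, elliptic and nilpotent parts.

\begin{df}
An admissible action is said to be
\begin{enumerate}
\item of {\em nilpotent type} if $\fg = \fs$ is semi-simple and $x := f$ is nilpotent,
\item of {\em elliptic type} if $\fg = \fs \oplus \R z$ with $\fs$ semi-simple or zero, $z$ central and $f(z) = 1$, and if $x := f|_\fs$ satisfies $x_h = 0$.
\end{enumerate}
\end{df}

Our goal in this section and the next is the following.

\begin{prop} \label{prop:algebraic}
If $G$ acts admissibly on $M$, then $M$ is $K$-algebraic for each compact connected subgroup $K \subset G$.
\end{prop}

Only the case $K = 1$ is needed for the Main Theorem, but the induction requires the equivariant statement. It suffices to verify it for one maximal compact subgroup, since these are connected and conjugate. We begin with a criterion for $M$ to be induced.

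\begin{lem} \label{lem:criterion}
Let $M = G/H$ be admissible, and let $L \subsetneq G$ be a closed connected subgroup with $H \subset L$ and $f|_\fl \neq 0$. Suppose that $A$ is a connected normal Lie subgroup of $L$ such that
\[
f(\fa) = 0, \qquad A \cdot f = f + \fl^\perp \qquad \mbox{and} \qquad A_f \subset H,
\]
where $A_f$ is the stabilizer of $f$. If Proposition~\ref{prop:algebraic} holds in dimensions less than $\dim M$, then it holds for $M = G/H$.
\end{lem}

\begin{proof}
We assert that the connected group $H' := AH$ is closed. Let $a_n h_n \to g \in L$, and write $h_n \cdot f = c_n f$. Restricting $a_n h_n \cdot f = c_n\, a_n \cdot f$ to $\fl$, we see that $c_n$ has a positive limit. So $a_n \cdot f$ converges in $f + \fl^\perp \cong A/A_f$. After moving a factor in $A_f \subset H$ from $a_n$ to $h_n$, we may assume that $a_n$ converges in $A$. Then $h_n$ converges in $H$, and $g \in H'$.

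Now $f$ vanishes on $\fh' = \fa + \fh$, and $H'$ preserves the ray of $f|_\fl$. Thus, $f|_\fl$ defines an invariant cooriented hyperplane field on $M' := L/H'$. For $E := G \times_L M' = G/H'$ we have $\Ind(E) = G \times_{H'} \Sigma$, where $\Sigma$ is the set of rays through $f + \fl^\perp$. By hypothesis, $H'$ is transitive on $\Sigma$, and the stabilizer of $\R_+ f$ is $A_f H = H$. Hence $\Ind(E) = G/H$, and the tautological hyperplane field is the one defined by $f$. It follows that $M'$ is a contact manifold of dimension $\dim M - 2 \dim G/L$ on which $L$ acts admissibly.

Let $C \subset K$ and $V$ be as in Theorem~\ref{thm:Mostow}. Choose a $K$-invariant connection on the principal bundle $G \to G/L = K \times_C V$. Parallel transport along the rays of $V$ identifies this bundle with the pullback of its restriction $K \times_C L$ to the zero section. Therefore, $E \cong K \times_C (V \times M')$, and Lemma~\ref{lem:induce} applies.
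\end{proof}

\begin{prop} \label{prop:reduce}
If Proposition~\ref{prop:algebraic} holds for all actions of nilpotent or elliptic type, then it holds in general.
\end{prop}

\begin{proof}
We use induction on $\dim M$, and we may always replace $G$ by its effective quotient.

Let $\fa_1 \subset \fg$ be a non-zero abelian ideal, so that $f|_{\fa_1} \neq 0$. Put $\fa := \fa_1 \cap \ker f$, and let $L \supset H$ be the identity component of the stabilizer of the ray of $f|_{\fa_1}$. Then $\fl = \{ X \mid f([X, \fa]) = 0 \}$ contains $\fa_1$, and $\fa \cdot f = \fl^\perp$. For $X \in \fa$ we have $(\ad X)^2 = 0$ and hence $\exp(X) \cdot f = f + X \cdot f$. If $X \cdot f = 0$, then $X \in \fh$ by (\ref{eq:h}). So if $L \neq G$, then Lemma~\ref{lem:criterion} applies with $A := \exp \fa$. If $L = G$, then $\fa$ is an ideal contained in $\ker f$, whence $\fa = 0$. Thus, for any effective admissible action on $M$ we may assume that
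\begin{equation} \label{eq:small}
\mbox{all abelian ideals of $\fg$ have dimension at most one.}
\end{equation}

Suppose first that $H$ fixes $f$, so that $f$ defines an invariant contact form $\alpha$. Its Reeb field is complete, since it commutes with the transitive group $G$. We enlarge $G$ by the Reeb flow. The action remains admissible, as $\pi_1(G) \to \pi_1(M)$ is still onto. So we may assume that (\ref{eq:small}) holds and that $\fg$ has a central element $z$ with $f(z) = 1$.

The nilradical $\fn$ of $\fg$ has center $\R z$ by (\ref{eq:small}). It is at most $2$-step nilpotent, for otherwise the second last non-zero term of its lower central series would violate (\ref{eq:small}). Hence $\Omega := f([\ ,\ ])$ is symplectic on $W := \fn \cap \ker f$.

Let $W \neq 0$, and let $G' \supset H$ be the stabilizer of $f|_\fn$. The orbit of $f|_\fn$ is the affine hyperplane $\{ \nu \in \fn^* \mid \nu(z) = 1 \}$, and $w \mapsto \exp(w) \cdot f|_\fn$ is a diffeomorphism from $W$ onto it. Thus, $G'$ is connected, and
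\[
W \times G'/H \longrightarrow M, \qquad (w, m) \longmapsto \exp(w) \cdot m
\]
is a $G'$-equivariant diffeomorphism. Since $\exp(-w)\, d\exp(w) = dw - \frac12 [w, dw]$, it pulls $\alpha$ back to $\alpha|_{G'/H} - \frac12 \Omega(w, dw)$. In particular, $G'/H$ is a contact manifold. As $K$ has a fixed point in the affine hyperplane, we may assume that $K \subset G'$. The claim now follows from the induction hypothesis and Lemma~\ref{lem:product}.

Let $W = 0$. The radical $\fr$ satisfies $[\fg, \fr] \subset \fn = \R z$, so it is nilpotent, and $\fg = \fs \oplus \R z$ with a Levi subalgebra $\fs$. Let $x := f|_\fs$. If $x_h = 0$, then the action is of elliptic type. Otherwise, let $\fl$ and $\fa$ be the sums of the eigenspaces of $\ad x_h$ in $\fg$ with non-negative and with positive eigenvalues, respectively. Let $L$ and $A$ be the corresponding connected subgroups. Then $L$ is closed and contains $H$, we have $f(\fa) = 0$, and $\fl^\perp$ is identified with $\fa$. The orbit $\Ad(A) x$ is open in $x + \fa$ because $\ad x$ is invertible on $\fa$, and it is closed because $A$ acts unipotently. So it equals $x + \fa$, and the discrete group $A_f$ is trivial as $x + \fa$ is simply connected. Again, Lemma~\ref{lem:criterion} applies.

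Suppose now that $H$ does not fix $f$, so that $X \cdot f = f$ for some $X \in \fh$. If $\fg$ is semi-simple, then this forces $f$ to be nilpotent, and the action is of nilpotent type. Otherwise, (\ref{eq:small}) yields an ideal $\R z$ with $f(z) = 1$, and $[X, z] = -z$. Let $G_1$ be the stabilizer of $z$. Then
\[
G = G_1 \rtimes \exp(\R X) \qquad \mbox{and} \qquad H = (H \cap G_1) \rtimes \exp(\R X).
\]
So $G_1$ acts admissibly on $M$ and contains $K$. Moreover, $H \cap G_1$ fixes $f$, since it fixes $z$ and $\R_+ f$. Thus the previous case applies to $G_1$.
\end{proof}

\section{Actions of nilpotent and elliptic type} \label{sec:orbits}

Throughout this section, the action is of one of these two types. Let $S$ be the adjoint group of $\fs$, and let $\cO := \Ad(S) x$ with its orbit form $\omega$. We choose a Cartan decomposition $\fs = \fk_0 \oplus \fp$ such that $K$ maps into the maximal compact subgroup $K_0 \subset S$. Let $\theta$ be the complex linear extension of the Cartan involution, and let $\fu := \fk_0 \oplus i\fp$.

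After moving the base point, we may assume that $\tau := x_e \in \fk_0$ and that $x_n$, if non-zero, belongs to a Cayley triple in the centralizer of $\tau$. This means that
\[
x = \tau + \sigma_1 + i\sigma_2, \qquad \sigma_1 \in \fk_0, \quad \sigma_2, \sigma_3 \in i\fp,
\]
with $\tau$ and $\sigma_i$ as in Theorem~\ref{thm:Nahm}. In the notation of that theorem, $e \in \fp_\C$ and $[\sigma_1, e] = ie$, and $P$ is $\theta$-invariant. Let $Q := P \cap (K_0)_\C$ and $\fv := \fn \cap \fp_\C$. Let $\cO'$ be the orbit of $e$ under the centralizer of $\tau$ in $(K_0)_\C$, which is a Levi factor of the parabolic subgroup $Q$.

The next statement is the Kostant--Sekiguchi--Vergne correspondence (\cite{Ve, Bi2}). We derive it from Theorem~\ref{thm:Nahm} in order to keep track of its symmetries.

\begin{prop} \label{prop:Kaehler}
There is a $K_0$-equivariant diffeomorphism
\[
\cO \cong X_0 := (K_0)_\C \times_Q (\cO' + \fv)
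\]
which takes $x$ to $[1, e]$ and $\omega$ to a K\"ahler form. For the action $c \cdot [g, \xi] := [g, c\xi]$ of $\C^*$, the following hold.
\begin{enumerate}
\item The circle $S^1 \subset \C^*$ preserves $\omega$ and is generated by a $K_0$-invariant Hamiltonian.
\item If $\tau = 0$, then $c \in \R_+$ acts on $\cO \subset \fs$ as multiplication by $c$.
\end{enumerate}
\end{prop}

\begin{proof}
The closure of $\exp(\R\tau)$ is a torus in $K_0$. Let $\gamma_0$ be an algebraic one parameter subgroup of its complexification with positive weights on $\fn$.

We first observe that a $U$-equivariant biholomorphism of $(\cM, I_1)$ which fixes $m_0$ and preserves $\beta$ is the identity. Indeed, it is $U_\C$-equivariant, so it preserves the set of points $m$ with $\lim_{t \to 0} \gamma_0(t) m = m_0$. This set is $[1, e + \fn]$. It meets every $U_\C$-orbit, and $\beta$ is injective on it.

The map $\iota(T) := (\theta T_0, \theta T_1, -\theta T_2, -\theta T_3)$ is an $I_1$-holomorphic isometric involution of $\cM$. It fixes $m_0$, and it satisfies $\iota(um) = \theta(u) \iota(m)$ for $u \in U$ and $\beta \circ \iota = -\theta \circ \beta$. By our observation, $\iota[g, \xi] = [\theta g, -\theta \xi]$. Comparing tangent spaces, we see that $(K_0)_\C/Q$ is a component of the fixed point set of $\theta$ in $U_\C/P$, and that $\cO'$ is a component of $\cO_1 \cap \fp_\C$. Thus, $X_0$ is the component of $m_0$ in the fixed point set of $\iota$.

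On the other hand, $\mu$ transforms $\iota$ into the conjugation of $\fs_\C$ with respect to $\fs$. So it maps $X_0$ onto the component $\cO$ of $\Ad(U_\C) x \cap \fs$, and it takes the K\"ahler form $\omega_1|_{X_0}$ to $\omega$.

For $s \in \R$, multiply $T_2 + iT_3$ by $e^{is}$, and then apply a gauge transformation which equals $1$ at $t = 0$ and $\exp(-s\sigma_1)$ for large $t$. This defines a $U$-equivariant $I_1$-holomorphic isometry of $\cM$. It multiplies $\beta$ by $e^{is}$ and maps $m_0$ to $\exp(s\sigma_1) m_0 = [1, e^{is} e]$. By our observation, it is the action of $e^{is}$.

This action preserves the moment map $T_1(0)$. So if $\zeta$ is its generator, then the closed form $\omega(\zeta, \cdot)$ vanishes on all $K_0$-orbits. By Theorem~\ref{thm:Mostow}, $\cO$ has a deformation retraction onto one of them. Hence $\omega(\zeta, \cdot)$ is exact, with a $K_0$-invariant primitive.

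Finally, if $\tau = 0$, then $\beta$ is injective, and $T(t) \mapsto c\, T(ct)$ multiplies both $\mu$ and $\beta$ by $c$.
\end{proof}

Next we dispose of infinite coverings. Let $\tilde M := M$ in the elliptic case, and let $\tilde M$ be the symplectization of $M$ in the nilpotent case. By (\ref{eq:h}), in both cases $\tilde M = G/\tilde H$, where $\tilde H$ maps onto the identity component $S_x^0$ of the stabilizer of $x$ in $S = G/Z(G)$. Thus, $\tilde M$ is a principal bundle over the finite cover $S/S_x^0$ of $\cO$, with structure group
\[
\Lambda := Z(G)/(Z(G) \cap \tilde H).
\]
This group is abelian, and $\Lambda/\Lambda^0$ is finitely generated. The identity component $\Lambda^0$ is trivial in the nilpotent case, and it is the Reeb flow, generated by $z$, in the elliptic case.

Therefore, $\Lambda$ has discrete cocompact subgroups $\Gamma$ whose non-trivial elements avoid any given compact set. So any relatively compact $K$-invariant open subset of $M$ embeds equivariantly into some $M/\Gamma$. It remains to show that $M/\Gamma$ is the link of an algebraic $K$-cone.

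\begin{lem} \label{lem:nilpotent}
In the nilpotent case, $M/\Gamma$ is the link of an algebraic $K$-cone.
\end{lem}

\begin{proof}
The manifold $Y := \tilde M/\Gamma$ is a finite cover of $\cO \cong X_0 = \Ad((K_0)_\C) e$. So it is a quasi-affine variety which is homogeneous under the complexification of a finite cover $\hat K$ of $K_0$, and $K$ acts through $\hat K$. The $\hat K$-finite holomorphic functions on $Y$ are regular, and they are dense by the Peter--Weyl theorem.

The action of $\C^*$ on $X_0$ lifts to an effective action of an $m$-fold cover of $\C^*$ on $Y$, for some $m$. This action is free, as it commutes with the transitive group $\hat K_\C$. It exhibits $Y$ as a $\C^*$-bundle over a homogeneous variety, and the last two conditions of Definition~\ref{df:cone} hold.

Let $D$ generate the dilations of $\cO$. The tautological form of the symplectization $Y$ is $\lambda = \omega(D, \cdot)$. By Proposition~\ref{prop:Kaehler}, $JD$ generates the circle action and preserves $\lambda$. For $\rho := \lambda(JD) > 0$ we thus get $d\rho = -\omega(JD, \cdot)$, i.e., $\lambda = 2 d^c \rho$. The function $\ph := \frac2m \log \rho$ has the required homogeneity. On the complex orthogonal complement of $D$, the form $dd^c \ph$ is a positive multiple of $\omega$. Hence $(Y, \ph)$ is an algebraic $K$-cone, and its link $(\rho^{-1}(1), \ker \lambda)$ is $M/\Gamma$.
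\end{proof}

\begin{lem} \label{lem:elliptic}
In the elliptic case, $N := M/\Gamma$ is the link of an algebraic $K$-cone.
\end{lem}

\begin{proof}
The Reeb flow makes $N$ a principal circle bundle over a finite cover $X$ of $\cO \cong X_0$. After rescaling $f$, we may assume that its period is $2\pi$. The invariant contact form $\alpha$ is then a connection whose curvature is the K\"ahler form $\omega$. So $Y := N \times_{S^1} \C^*$ is a holomorphic $\C^*$-bundle, and $\ph[n, c] := \log |c|^2$ satisfies the first condition of Definition~\ref{df:cone}, with $d^c \ph|_N = \alpha$. We have to give $Y$ an algebraic structure and to verify the other two conditions.

Let $\hat K$ be the identity component of the group of pairs consisting of an element of $K_0 \times S^1$ and an automorphism of $(N, \alpha)$ which covers its action on $X_0$. Since this action is Hamiltonian, $\hat K \to K_0 \times S^1$ is onto. Its kernel is a finite extension of the Reeb circle. So $\hat K$ is compact, $K$ acts through $\hat K$, and
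\[
\hat\fk = \fk_0 \oplus \R\zeta \oplus \R z,
\]
where $\zeta$ is central and lifts the generator of $S^1$. The complexified vector fields are complete on $X$ and hence on $Y$, so that $\hat K_\C$ acts holomorphically on $Y$.

The variety $X_0$ fibers over the homogeneous space $(K_0)_\C \times_Q \cO'$ with the contractible fiber $e + \fv$. Hence
\[
X = \hat K_\C \times_B (e + \fv)
\]
for an algebraic subgroup $B$ of the preimage $\hat Q \subset \hat K_\C$ of $Q \times \C^*$. Let $h := -2i\sigma_1$, so that $[h, e] = 2e$. For a large integer $l$, let $\gamma$ be a one parameter subgroup of $\hat K_\C$ which lifts a positive power of
\[
t \longmapsto (t^h \gamma_0(t)^l,\ t^{-2}) \in (K_0)_\C \times \C^*,
\]
with $\gamma_0$ as in the proof of Proposition~\ref{prop:Kaehler}. Then $\gamma$ lies in $B$, fixes $e$, and has positive weights on $\fv$ and on the unipotent radical of $Q$. In the Levi factor of $Q$, the stabilizer of $\C e$ lies in the parabolic subgroup defined by $h$. So $b_0 := \lim_{t \to 0} \gamma(t) b \gamma(t)^{-1}$ exists for all $b \in B$, and $b \mapsto b_0$ is an algebraic homomorphism onto the centralizer $B_0$ of $\gamma$ in $B$. An element commuting with $e$ and $h$ commutes with all $\sigma_i$. Thus, the Lie algebra of $B_0$ is the complexification of
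\begin{equation} \label{eq:B0}
\fc \oplus \R(\sigma_1 - \zeta) \oplus \R z \subset \hat\fk,
\end{equation}
where $\fc \subset \fk_0$ is the centralizer of $\tau, \sigma_1, \sigma_2, \sigma_3$. In particular, $B_0$ is reductive. Therefore, the character $\chi$ by which it acts on the fiber of $Y$ at $e$ is algebraic. We extend it to $B$ by $\chi(b) := \chi(b_0)$.

Over $e + \fv$, take a holomorphic section of the line bundle associated to $Y$ which does not vanish at $e$. Averaging over $\gamma(S^1)$, we obtain such a section $s$ with $\gamma(t) s(v) = \chi(\gamma(t)) s(\gamma(t) v)$. Its zero set is closed and $\gamma$-invariant and does not contain $e$, so it is empty. Write $b\, s(v) = c(b, v) s(bv)$ for $b \in B$. Then $c(b, v) = c(\gamma(t) b \gamma(t)^{-1}, \gamma(t) v)$, and letting $t \to 0$ gives $c(b, v) = \chi(b)$. Thus,
\[
Y = \hat K_\C \times_B ((e + \fv) \times \C^*_\chi)
\]
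is algebraic, and so is the action of $\hat K_\C$. Let $\cL$ be the line bundle belonging to $Y$.

The $\hat K$-finite holomorphic sections of $\cL^k$ are dense. Each of them lies in a finite dimensional rational $\hat K_\C$-module of sections. The elements of this module are $\gamma$-finite, so their restrictions to $e + \fv$ are polynomials. It follows that they are regular on $X$. This is the third condition.

It remains to show that $\cL$ is ample. On (\ref{eq:B0}), the weight of $\chi$ is the value at $x$ of the moment map of $d\alpha$. On $\fc$, this value is $\langle x, \cdot \rangle = \langle \tau, \cdot \rangle$, since $\fc$ is orthogonal to $\sigma_i = -[\sigma_j, \sigma_k]$. So we may extend $\langle \tau, \cdot \rangle$ from $\fk_0$ to a linear form $\nu_0$ on $\hat\fk$ which agrees with the weight of $\chi$ on (\ref{eq:B0}).

Now $\nu_0$ lies in the real span of the weights of the characters of $\hat Q$. By the choice of $P$, it lies in the open cone of those elements whose orbit form is a K\"ahler form on $\hat K_\C/\hat Q = (K_0)_\C/Q$. The condition of agreeing with the weight of $\chi$ on (\ref{eq:B0}) defines an affine subspace over $\Q$. So this cone also contains a rational element which satisfies the condition. Clearing denominators, and taking a further multiple to account for the components of $B$, we find $k > 0$ and an ample line bundle on $(K_0)_\C/Q$ whose pullback to $X$ is $\cL^k$. The map $X \to (K_0)_\C/Q$ is quasi-affine, because $X$ is finite over the locally closed subvariety $X_0$ of $(K_0)_\C/Q \times \fp_\C$. Hence $\cL$ is ample.
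\end{proof}

Together with Proposition~\ref{prop:reduce}, these two lemmas prove Proposition~\ref{prop:algebraic}.

\section{Fillings of algebraic cones} \label{sec:filling}

The last ingredient makes no reference to group actions.

\begin{prop} \label{prop:filling}
Let $N$ be the link of an algebraic cone $(Y, \ph)$ over $X$, where $n := \dim_\C X \geq 1$. Then each compact subset of $N$ has a neighborhood which is contactomorphic to an open subset of the strictly pseudoconvex boundary of a compact K\"ahler manifold.
\end{prop}

The proof requires three lemmas. The first is a variant of the construction of peak sections (cf. \cite{Ti}). It uses the following estimate from \cite{De}. Suppose that a K\"ahler $n$-fold $(X, \omega)$ also admits a complete K\"ahler metric, and that $F$ is a Hermitian line bundle with curvature $\geq \omega$. Then each $\bar\partial$-closed $F$-valued $(n,1)$-form $g$ in $L^2$ equals $\bar\partial u$ for some $u$ with $\|u\| \leq \|g\|$. Recall that smooth quasi-projective varieties admit complete K\"ahler metrics.

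\begin{lem} \label{lem:approx}
For each compact $D \subset X$ and $\eps > 0$, there are $k > 0$ and regular sections $s_0, \ldots, s_m$ of $\cL^k$ which define a locally closed embedding $X \to \PP^m$ and satisfy
\begin{equation} \label{eq:approx}
\left| \frac1k \log \sum_i |s_i|^2 - \ph \right| < \eps \quad \mbox{over $D$.}
\end{equation}
\end{lem}

\begin{proof}
Fix $\delta > 0$ and $x \in D$. Choose a coordinate ball $\{|w| < 1\}$ centered at $x$, and a trivialization of $\cL$ on it in which the weight of the metric $e^{-\ph}$ has absolute value less than $\delta$. Let $0 \leq \kappa \leq 1$ be a cutoff function on this ball which equals $1$ near $x$. Below, $c$ denotes constants independent of $k$.

For large $k$, the metric $e^{-k\ph} |w|^{-2n\kappa}$ on $\cL^k$ has curvature $\geq dd^c \ph$ on the quasi-projective variety $X \setminus \{x\}$. With $dw := dw_1 \wedge \ldots \wedge dw_n$, we may thus solve $\bar\partial u = \bar\partial \kappa \wedge dw$ there, with
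\[
\int |u|^2 e^{-k\ph} |w|^{-2n\kappa} \leq c\, e^{k\delta}.
\]
This bound forces $u$ to extend holomorphically across $x$ and to vanish there. So $v := \kappa\, dw - u$ is a holomorphic section of $K_X \otimes \cL^k$ with $v(x) = dw$ and $\int |v|^2 e^{-k\ph} \leq c\, e^{k\delta}$, where $K_X$ is the canonical bundle. The mean value inequality, applied on balls on which the weight varies by less than $\delta$, gives $|v|^2 e^{-k\ph} \leq c\, e^{2k\delta}$ on $D$.

As $\cL$ is ample, some $K_X^{-1} \otimes \cL^{k_0}$ has a section which does not vanish at $x$. We multiply $v$ by it and approximate the product by a regular section $s$ of $\cL^d$, $d := k + k_0$. For large $k$ we obtain
\[
\frac1d \log |s|^2 < \ph + 3\delta \ \mbox{ over $D$}, \qquad \frac1d \log |s|^2 > \ph - 2\delta \ \mbox{ over a neighborhood of $x$.}
\]
Finitely many of these neighborhoods cover $D$. We raise the corresponding sections to powers of a common degree, again called $k$. If $k$ is large and $4\delta < \eps$, then they satisfy (\ref{eq:approx}). We may assume that $\cL^k$ is very ample, and we append small multiples of sections which define an embedding.
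\end{proof}

\begin{lem} \label{lem:smooth}
In Lemma~\ref{lem:approx} we may assume that the closure $\hat X$ of $X$ in $\PP^m$ is smooth, and that $\hat X \setminus X$ is a divisor with simple normal crossings.
\end{lem}

\begin{proof}
By Hironaka's theorem, such a compactification $\hat X$ is obtained from the closure of $X$ by blowing up centers which do not meet $X$. So $\hat X$ has a very ample line bundle which restricts to $\cL^l$ on $X$ for some $l > 0$. Let $\{t_j\}$ be a basis of its sections. The products $s_{i_1} \cdots s_{i_a} t_j$ embed $\hat X$, they have degree $ak + l$, and the sum of their squared moduli is $(\sum |s_i|^2)^a \sum |t_j|^2$. For large $a$, they satisfy (\ref{eq:approx}).
\end{proof}

The cone over $\hat X \subset \PP^m$ contains only the quotient $Y/\Z_k$. This does not suffice, since tightness need not pass to finite covers. We therefore allow multiple fibers at infinity.

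\begin{lem} \label{lem:Seifert}
In the situation of Lemma~\ref{lem:smooth}, there is a finitely generated graded algebra $R = \bigoplus_{d \geq 0} R_d$ with $R_0 = \C$ and $s_i \in R_k$, such that the complement $\hat Y$ of the vertex in $\Spec R$ is smooth and contains $Y$ as a $\C^*$-invariant open subset.
\end{lem}

\begin{proof}
Let $E_j$ be the components of $\hat X \setminus X$, and extend $\cL$ to a line bundle $\hat\cL$ on $\hat X$. The hyperplane bundle of $\hat X$ is $\hat\cL^k(\sum c_j E_j)$ for some $c_j \in \Z$. Since ampleness is an open condition, there are reduced fractions $a_j/p_j > c_j/k$, whose denominators are distinct primes, such that the $\Q$-line bundle $\hat\cL(\Delta)$ with $\Delta := \sum (a_j/p_j) E_j$ is ample. Put
\[
\cL_d := \hat\cL^d(\lfloor d\Delta \rfloor) \qquad \mbox{and} \qquad R_d := H^0(\hat X, \cL_d).
\]
Then $s_i \in R_k$. By \cite{Dz} (see also \cite[section 1]{Kol}), $R$ is finitely generated and $\hat Y$ is the Seifert bundle $\Spec_{\hat X} \bigoplus_{d \in \Z} \cL_d$, which equals $Y$ over $X$.

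The smoothness of $\hat Y$ is a special case of the criterion in \cite[section 2]{Kol}, and it can be seen as follows. Near a point lying exactly on $E_1, \ldots, E_q$, the space $\hat Y$ is modelled on the toric variety whose cone is spanned by the vectors $(p_j e_j, a_j) \in \Z^q \times \Z$, times $\C^{n-q}$. The maximal minors of these vectors are, up to sign, $\prod_i p_i$ and $a_j \prod_{i \neq j} p_i$. They have no common factor, so the vectors are part of a basis.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:filling}.}
Let $D_0 \subset X$ be a compact neighborhood of the image of the given compact set, and let $D$ be a compact neighborhood of $D_0$. Choose a smooth function $\eta$ on $X$ which equals $-1$ on $D_0$ and $1$ outside a compact subset of the interior of $D$. For small $\eps > 0$, $(Y, \ph + 2\eps\eta)$ is again an algebraic cone. We apply the three lemmas to it, with these $D$ and $\eps$.

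Call a smooth function $\psi$ on an invariant open subset of $\hat Y$ {\em positive} if $\psi(cy) = \psi(y) + \log |c|^2$ and $dd^c \psi$ is positive transversally to the $\C^*$-orbits. Let $g_i$ be homogeneous generators of $R$ of degrees $d_i > 0$, and define $\psi_0$ on $\hat Y$ by $\sum |g_i|^2 e^{-d_i \psi_0} = 1$. Then $\psi_0$ is positive, because its zero set is the intersection of $\hat Y$ with a sphere and hence is strictly pseudoconvex. For $\delta > 0$ let
\[
\psi := \frac1k \log \left( \sum |s_i|^2 + \delta e^{k\psi_0} \right).
\]
Since $dd^c \psi \geq \delta e^{k(\psi_0 - \psi)} dd^c \psi_0$, the function $\psi$ is positive on $\hat Y$. If $\delta$ is small, then $|\psi - \ph - 2\eps\eta| < \eps$ over $D$ by (\ref{eq:approx}). Thus, $\psi < \ph - \eps$ over $D_0$, and $\psi > \ph + \eps$ near the boundary of $D$.

Let $\hat\ph$ be a regularized maximum of $\ph$ and $\psi$ over $D$, which equals the maximum where $|\ph - \psi| \geq \eps$, and let $\hat\ph := \psi$ elsewhere. Then $\hat\ph$ is positive on $\hat Y$ and equals $\ph$ over $D_0$. So $\hat N := \hat\ph^{-1}(0)$ is a closed strictly pseudoconvex hypersurface which coincides with $N$ over $D_0$. It bounds a compact neighborhood of the vertex in $\Spec R$. A resolution of the vertex is quasi-projective, hence K\"ahler, and the preimage of this neighborhood is the required filling.
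\hfill\rule{.5em}{1em}

\bigskip\noindent{\bf Proof of the Main Theorem.}
The universal cover of the identity component of the given group acts admissibly on the universal cover of $M$. So the first assertion follows from Propositions~\ref{prop:algebraic} and \ref{prop:filling}. An overtwisted disc in $M$, or in a covering of $M$, is compact and contractible, so it lifts together with a neighborhood to the universal cover. It would then embed into a closed weakly fillable contact manifold, contradicting Theorem~\ref{thm:SSZ}.
\hfill\rule{.5em}{1em}

\end{document}
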